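\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}

\title{Triangle-free Artin groups are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is an old question whether every Artin group is linear.
The answer is known to be yes for groups of spherical type,
for right-angled groups, and for a few other families.
We prove that it is yes for all triangle-free Artin groups,
and more generally whenever each triangle of the defining graph
has two edges labelled $2$.
In particular these groups are residually finite.
Bigelow found an element in the kernel of the Burau representation of $B_5$
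from two arcs whose twisted intersection number cancels to zero.
We define a pairing of this kind for every Artin group,
using one indeterminate for each missing edge,
and show that in the groups above it never cancels.
\end{abstract}

\noindent{\small {\bf AMS classification:} 20F36; 20E26, 20C08.\\
{\bf Keywords:} Artin group, Burau representation, linear group.}

\section{Introduction}
\label{INTRO}

We begin with the groups and the representation that we will study.
Let $S$ be a set with $n$ elements.
To each pair of distinct elements $s,t\in S$
assign a label $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$.

\begin{defn}
The {\em Artin group} $A=A(S)$ has generating set $S$,
and one relation
\[
sts\cdots = tst\cdots \qquad\mbox{($m_{st}$ letters on each side)}
\]
for each pair with $m_{st}<\infty$.
\end{defn}

The {\em defining graph} has vertex set $S$
and an edge labelled $m_{st}$ for each such pair.
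A {\em clique} is a subset of $S$ in which all labels are finite,
and a {\em triangle} is a clique with three elements.
For $X\subset S$, let $A_X$ be the subgroup of $A$ generated by $X$.
It is the image of the Artin group $A(X)$ obtained by restricting the labels.
For $a\in S$ we abbreviate $A_{S\setminus\{a\}}$ to $A^a$.

Let $\Lambda$ be the polynomial ring over $\R[q,q^{-1}]$
with one indeterminate $x_{st}=x_{ts}$ for each pair with $m_{st}=\infty$.
Define a symmetric $S\times S$ matrix $C$ over $\Lambda$ by
\[
C_{st}=
\begin{cases}
1+q^2 & \mbox{if } s=t,\\
-2q\cos(\pi/m_{st}) & \mbox{if } s\neq t \mbox{ and } m_{st}<\infty,\\
x_{st} & \mbox{if } m_{st}=\infty.
\end{cases}
\]
Let $E_{st}$ denote the matrix units.
The {\em generic Burau representation} of $A$ is given by
\[
\rho(s)=I-E_{ss}C.
\]
Putting every $x_{st}$ equal to $-2q$ gives the usual Burau representation
of an Artin group, as in \cite{BQ} up to the sign of $q$.
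For a braid group there are no $x_{st}$,
and $\rho$ is the reduced Burau representation with parameter $q^2$.

Our main theorem is as follows.

\begin{thm}
\label{main}
Suppose that every triangle in the defining graph of $A$
has at least two edges labelled $2$.
Then $\rho$ is faithful.
Consequently $A$ embeds in $GL_n(\R)$ and is residually finite.
\end{thm}

The hypothesis holds for all triangle-free Artin groups, whatever their labels,
and for all even Artin groups of FC type.
Some hypothesis is needed,
since $\rho$ is not faithful for the braid group $B_5$ \cite{B99}.
(Faithfulness for $B_4$ is announced in \cite{BBB}. We do not use this.)
We do not settle linearity for Artin groups with other triangles.

Linearity was known for braid groups \cite{B01,Kr},
for all Artin groups of spherical type \cite{CW,Di},
and for right-angled Artin groups \cite{Hu,HW}.
It was also known for certain affine groups that embed in braid groups,
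and, by way of graph manifolds \cite{PW}, when the defining graph is a tree.
Residual finiteness was known in more cases.
These include even groups of FC type \cite{BMP},
and the families in \cite{BJP} and \cite{Ja}.
Goldman \cite{Go} proved it for triangle-free groups
that have no square with all labels $2$.
To our knowledge, linearity is new for both Goldman's groups
and even groups of FC type,
and residual finiteness is new for triangle-free groups in general.

The idea comes from Bigelow's criterion \cite[Theorem 1.4]{B99},
which builds on work of Moody \cite{Mo} and Long and Paton \cite{LP}.
Two arcs in the punctured disc have a twisted intersection number,
which is a Laurent polynomial.
The Burau representation has a kernel precisely when this polynomial vanishes
for suitable arcs that cannot be pulled apart.
We will use this principle in the positive direction.

A general Artin group has no disc, but it has a substitute for arcs.
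In a braid group, $A^a$ is the stabilizer of an arc that cuts the disc in two.
Its cosets correspond to arcs,
and cosets that meet correspond to arcs that can be pulled apart.
So we look for a pairing on cosets.
We will see in Lemma~\ref{basic} that for each $g\in A$
there is a unique matrix $\Psi(g)$ over $\Lambda$ with
\[
\rho(g)=I-\Psi(g)C.
\]

\begin{defn}
Let $a,b\in S$, possibly equal,
and consider cosets $\alpha=gA^a$ and $\beta=hA^b$.
Their {\em pairing} is the matrix entry
\[
\langle\alpha,\beta\rangle=\Psi(g^{-1}h)_{ab}.
\]
By Lemma~\ref{basic} this does not depend on the choice of $g$ and $h$,
and it is zero if $\alpha$ meets $\beta$.
We say that $A$ is {\em sharp} if the pairing is zero in no other case.
Equivalently, for all $a,b\in S$ and $g\in A$,
\[
\Psi(g)_{ab}=0 \quad\Longrightarrow\quad g\in A^aA^b.
\]
\end{defn}

\begin{thm}
\label{reduce}
Let $A=A(S)$ be any Artin group.
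If $A(X)$ is sharp for every clique $X\subset S$,
then $A$ is sharp and $\rho$ is faithful.
\end{thm}

The proof isolates a leading term of the pairing that cannot cancel,
as Bigelow did for the Lawrence--Krammer representation in \cite{B01}.
The use of indeterminates to separate the factors of an amalgam is classical,
see for example \cite{Sh}.
The closest earlier results that we know are for right-angled groups,
namely the representations in \cite{Hu}
and the embedding in the Hecke algebra in \cite{Se}.
Several other questions about Artin groups are reduced to cliques in \cite{GP}.

Section~\ref{REDUCE} contains the proof of Theorem~\ref{reduce}.
In Section~\ref{MAIN} we show that Artin groups with two generators are sharp,
and deduce Theorem~\ref{main}.
We also show there that the theorem fails for the usual Burau representation.

Matrices act on column vectors,
and $e_s$ denotes the standard basis vector indexed by $s\in S$.

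\section{Proof of Theorem \ref{reduce}}
\label{REDUCE}

We first collect the formal properties of $\Psi$.

\begin{lem}
\label{basic}
The matrices $\rho(s)$ define a representation of $A$.
For each $g\in A$ there is a unique matrix $\Psi(g)$ over $\Lambda$
such that $\rho(g)=I-\Psi(g)C$. It has the following properties.
\begin{enumerate}
\item[(i)] For $g_1,\dots,g_k\in A$,
\[
\Psi(g_1\cdots g_k)=\sum_{r=1}^k\ \sum_{i_1<\dots<i_r}(-1)^{r-1}\,
\Psi(g_{i_1})\,C\,\Psi(g_{i_2})\,C\cdots C\,\Psi(g_{i_r}).
\]
\item[(ii)] If $g\in A_X$ then $\Psi(g)$ is zero outside its $X\times X$ block.
This block is the matrix $\Psi$ of any preimage of $g$ in $A(X)$.
\item[(iii)] If $v\in A^a$ and $w\in A^b$ then $\Psi(vgw)_{ab}=\Psi(g)_{ab}$.
\end{enumerate}
\end{lem}

\begin{proof}
To begin with, we work in the free group on $S$.
The determinant of $C$ is a polynomial in $q$ and the $x_{st}$
with constant term $1$.
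Thus $C$ is non-singular, and $\Psi(g)$ is unique if it exists.
Since $E_{ss}CE_{ss}=(1+q^2)E_{ss}$, the matrix $\rho(s)$ is invertible, and
\begin{equation}
\label{power}
\Psi(s^k)=\frac{1-(-q^2)^k}{1+q^2}\,E_{ss}
\end{equation}
for all $k\in\Z$.
Multiplying out $\prod(I-\Psi(g_i)C)$ gives the existence of $\Psi$
for all words, together with (i).
Applying (i) to the letters of a word in $X$ gives (ii).
For (iii), note that row $a$ of $\Psi(v)$ and column $b$ of $\Psi(w)$
are zero, by (ii).
So the only term in the expansion of $\Psi(vgw)$
that contributes to the $(a,b)$ entry is $\Psi(g)$.

It remains to check the relation for a pair with $m=m_{st}<\infty$.
By (ii) and the uniqueness of $\Psi$, we can assume that $S=\{s,t\}$.
Put $\lambda=2\cos(\pi/m)$. Then
\begin{equation}
\label{ranktwo}
\rho(s)=\begin{pmatrix}-q^2&\lambda q\\0&1\end{pmatrix},
\qquad
\rho(t)=\begin{pmatrix}1&0\\ \lambda q&-q^2\end{pmatrix}.
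\end{equation}
In any group, if $j^2=1$ and $t=jsj$,
then the Artin relation between $s$ and $t$ is equivalent to
\begin{equation}
\label{jrel}
(sj)^m=(js)^m.
\end{equation}
Indeed, the two sides of (\ref{jrel}) are the two sides of the Artin relation
followed by $j^m$.
Let $P$ be the matrix that exchanges $e_s$ and $e_t$,
so that $\rho(t)=P\rho(s)P$.
The matrix $\rho(s)P$ has trace $\lambda q$ and determinant $q^2$,
hence distinct eigenvalues $qe^{\pm i\pi/m}$.
Its $m$th power is therefore scalar, and so equals the $m$th power
of the conjugate matrix $P\rho(s)$.
\end{proof}

We will use sharpness of smaller groups in the following form,
which is immediate from (ii).
Suppose $A(X)$ is sharp, $g\in A_X$ and $a,b\in X$. Then
\begin{equation}
\label{sub}
\Psi(g)_{ab}=0 \quad\Longrightarrow\quad
g\in A_{X\setminus\{a\}}\,A_{X\setminus\{b\}}.
\end{equation}

Now assume the hypothesis of Theorem~\ref{reduce}.
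We prove that $A$ is sharp by induction on $n$.
If $S$ is a clique there is nothing to prove.
Otherwise choose $c,d\in S$ with $m_{cd}=\infty$,
and put $x=x_{cd}$ and $Y=S\setminus\{c,d\}$.
By induction, (\ref{sub}) holds for every proper subset $X$ of $S$.

Let $a,b\in S$, and consider a double coset $A^agA^b$ other than $A^aA^b$.
We have to show that $\Psi(g)_{ab}\neq0$.
By (iii) we are free to choose the representative $g$.
The subgroups $A^c$ and $A^d$ generate $A$,
so we can write
\[
g=g_1\cdots g_k,\qquad g_i\in A^c\cup A^d.
\]
Choose $g$ and this expression so that $k$ is as small as possible.
Then $k\geq1$.

Suppose first that $k=1$.
Then $g\in A_X$, where $X$ is $S\setminus\{c\}$ or $S\setminus\{d\}$.
Both $a$ and $b$ lie in $X$, since otherwise $g$ would lie in $A^a$ or $A^b$.
Hence $\Psi(g)_{ab}\neq0$ by (\ref{sub}).

Now suppose that $k\geq2$.
By minimality, no two consecutive factors lie in the same subgroup $A^c$ or $A^d$.
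Thus each $g_i$ lies in exactly one of these subgroups, and they alternate.
In particular no $g_i$ lies in $A_Y$.
Put $u_i=c$ if $g_i\in A^d$, and $u_i=d$ if $g_i\in A^c$.
Then $g_i\in A_{X_i}$, where $X_i=Y\cup\{u_i\}$.

By (ii), none of the matrices $\Psi(g_i)$ involves $x$.
The matrix $C$ has degree one in $x$,
and the coefficient of $x$ is $E=E_{cd}+E_{dc}$.
So in the expansion (i), only the term with $r=k$ can contain $x^{k-1}$.
The coefficient of $x^{k-1}$ in $\Psi(g)$ is therefore
\[
(-1)^{k-1}\,\Psi(g_1)\,E\,\Psi(g_2)\,E\cdots E\,\Psi(g_k).
\]
Column $u_{i+1}$ of $\Psi(g_i)$ is zero, by (ii).
So the $i$th factor $E$ contributes only through its $(u_i,u_{i+1})$ entry.
It follows that the coefficient of $x^{k-1}$ in $\Psi(g)_{ab}$ is the single product
\begin{equation}
\label{lead}
(-1)^{k-1}\,\Psi(g_1)_{au_1}
\Bigl(\,\prod_{i=2}^{k-1}\Psi(g_i)_{u_iu_i}\Bigr)
\Psi(g_k)_{u_kb}.
\end{equation}

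We claim that no factor of (\ref{lead}) is zero.
If $\Psi(g_i)_{u_iu_i}=0$ then (\ref{sub}) gives $g_i\in A_Y$,
which we have excluded.

Next consider the first factor.
If $a\notin X_1$ then $g_1\in A^a$,
and deleting $g_1$ gives a shorter expression in the same double coset.
Thus $a\in X_1$.
If $\Psi(g_1)_{au_1}=0$ then (\ref{sub}) gives $g_1=vh$
with $v\in A^a$ and $h\in A_Y$.
But then
\[
v^{-1}g=(hg_2)\,g_3\cdots g_k
\]
is again a shorter expression in the same double coset.

The last factor is treated in the same way.
We have $b\in X_k$, since otherwise $g_k$ could be deleted.
If $\Psi(g_k)_{u_kb}=0$ then $g_k=hw$ with $h\in A_Y$ and $w\in A^b$,
so $gw^{-1}$ has a shorter expression.
This proves the claim.
Since $\Lambda$ is a domain, $\Psi(g)_{ab}\neq0$.
Thus $A$ is sharp.

Finally we show that $\rho$ is faithful.
The hypothesis of the theorem passes to every subset $X$ of $S$,
so (\ref{sub}) holds for all $X$.
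Taking $a=b$, we see that if $g\in A_X$, $a\in X$ and $\Psi(g)_{aa}=0$,
then $g\in A_{X\setminus\{a\}}$.
Removing generators one at a time, and using (ii) for the other inclusion,
we obtain
\begin{equation}
\label{parabolic}
A_X=\{\,g\in A : \Psi(g)_{aa}=0 \mbox{ for all } a\in S\setminus X\,\}
\end{equation}
for every $X\subset S$.
If $\rho(g)=I$ then $\Psi(g)=0$,
and the case $X=\emptyset$ shows that $g=1$.

\section{Proof of Theorem \ref{main}}
\label{MAIN}

The main case to consider is $S=\{s,t\}$ with $3\leq m=m_{st}<\infty$.
Here $\Lambda=\R[q,q^{-1}]$, and $\rho$ is given by (\ref{ranktwo})
with $\lambda=2\cos(\pi/m)$.
The next lemma is due to Lehrer and Xi \cite{LX}.
We include a short proof.
It uses the classical theorem of Hecke \cite{He} that the matrices
\[
U=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},
\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\]
generate a subgroup of $PSL_2(\R)$
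with defining relations $J^2=(UJ)^m=1$.

\begin{lem}
\label{dihedral_faithful}
If $S=\{s,t\}$ and $3\leq m_{st}<\infty$, then $\rho$ is faithful.
\end{lem}

\begin{proof}
Let $\hat A$ be the semidirect product of $A$ with a group of order two,
whose generator $j$ exchanges $s$ and $t$.
Then $\hat A$ is generated by $s$ and $j$,
with defining relations $j^2=1$ and (\ref{jrel}).
The element $z=(sj)^m$ commutes with $sj$, and with $j$ by (\ref{jrel}),
so it is central.
By Hecke's theorem, the homomorphism $\hat A\to PSL_2(\R)$
given by $s\mapsto U$ and $j\mapsto J$ has kernel $\langle z\rangle$.

Put $q=i$ in (\ref{ranktwo}), and replace the basis vector $e_t$ by $-ie_t$.
Then $\rho(s)$ becomes $U$ and $\rho(t)$ becomes $JUJ^{-1}$.
So if $\rho(g)=I$ then $g=z^k$ for some $k$.
The homomorphism $\hat A\to\Z$ with $s\mapsto1$ and $j\mapsto0$
shows that $g$ has exponent sum $km$.
Hence $1=\det\rho(g)=(-q^2)^{km}$, and $k=0$.
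\end{proof}

To pass from faithfulness to sharpness we use the fact that $\rho$ is unitary,
which was discovered by Squier \cite{Sq} for braid groups.

\begin{lem}
\label{dihedral_sharp}
If $S=\{s,t\}$ and $3\leq m_{st}<\infty$, then $A$ is sharp.
\end{lem}

\begin{proof}
Let $q=e^{i\theta}$ with $|\theta|<\pi/m$. Then
\[
G=q^{-1}C=\begin{pmatrix}2\cos\theta&-\lambda\\-\lambda&2\cos\theta\end{pmatrix}
\]
is real and positive definite.
Give $\C^2$ the inner product $(v,w)=\bar w^TGv$.
For $u\in S$ we have $\rho(u)v=v-q\,(v,e_u)\,e_u$.
This map fixes the orthogonal complement of $e_u$ and multiplies $e_u$ by $-q^2$,
so it is unitary.
Let $\omega_u=G^{-1}e_u$.
Then $\omega_s,\omega_t$ is the basis dual to $e_s,e_t$, and
\begin{equation}
\label{omega}
\rho(g)\,\omega_b=\omega_b-q\,\Psi(g)_{sb}\,e_s-q\,\Psi(g)_{tb}\,e_t.
\end{equation}
An identity between Laurent polynomials that holds for all these values of $q$
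holds in $\Lambda$.
By symmetry, there are two entries of $\Psi(g)$ to consider.

Suppose that $\Psi(g)_{ss}=0$.
By (\ref{omega}),
$(\rho(g)\omega_s,\omega_s)=(\omega_s,\omega_s)$.
The vectors $\rho(g)\omega_s$ and $\omega_s$ have the same length,
so they are equal.
Thus $\rho(g)$ preserves the orthogonal complement of $\omega_s$,
which is spanned by $e_t$.
It acts on this line by its determinant $(-q^2)^k$,
where $k$ is the exponent sum of $g$.
The map $\rho(t^k)$ has the same effect on $\omega_s$ and $e_t$.
Hence $\rho(g)=\rho(t^k)$, and $g=t^k\in A^s$ by Lemma~\ref{dihedral_faithful}.

Now suppose that $\Psi(g)_{st}=0$, and put $\psi=\Psi(g)_{tt}$.
Then $\rho(g)\omega_t=\omega_t-q\psi\,e_t$.
This vector has the same length as $\omega_t$, so
\[
q\psi+\overline{q\psi}=(q+q^{-1})\,|\psi|^2.
\]
Let $F=1-(1+q^2)\psi$.
The last equation gives $|F|^2=1$.
Since $F$ has real coefficients, $F(q)F(q^{-1})=1$ in $\Lambda$,
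and so $F=\pm q^l$ for some integer $l$.
But $F(i)=1$, which forces $F=(-q^2)^k$ for some integer $k$.
By (\ref{power}) this says that $\psi=\Psi(t^k)_{tt}$.
Therefore $\rho(g)\omega_t=\rho(t^k)\omega_t$.
Thus $h=t^{-k}g$ fixes $\omega_t$, and $\Psi(h)_{tt}=0$ by (\ref{omega}).
The first case, with $s$ and $t$ exchanged, gives $h\in A^t$.
Hence $g=t^kh\in A^sA^t$.
\end{proof}

An Artin group with one generator is sharp by (\ref{power}).

Now let $A$ be as in Theorem~\ref{main}, and let $X$ be a clique.
No vertex of $X$ lies on two edges of $X$ with labels greater than $2$.
So $X$ is a disjoint union of single vertices
and pairs with label at least $3$,
and all labels between different parts are $2$.
Thus $A(X)$ is the direct product of the Artin groups of these parts,
each of which is sharp.

Let $a,b\in X$ and $g\in A(X)$, and let $Z$ be the part containing $a$.
Write $g=vh$, where $h\in A(Z)$ and $v$ lies in the product of the other factors.
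In particular $v\in A(X)^a$.
If $b\notin Z$ then $h\in A(X)^b$, so $g\in A(X)^aA(X)^b$.
If $b\in Z$ then $\Psi(g)_{ab}=\Psi(h)_{ab}$ by Lemma~\ref{basic}(iii).
If this entry is zero, sharpness of $A(Z)$ shows that
$h$, and hence $g$, lies in $A(X)^aA(X)^b$.
Thus $A(X)$ is sharp.

By Theorem~\ref{reduce}, $\rho$ is faithful.
The entries of $\rho$ and $\Psi$ lie in the subring $\Lambda_0$ of $\Lambda$
generated by $q^{\pm1}$, the $x_{st}$,
and the algebraic numbers $2\cos(\pi/m_{st})$.
Sending $q$ and the $x_{st}$ to algebraically independent real numbers
embeds $\Lambda_0$ in $\R$, and hence $A$ in $GL_n(\R)$.
Finitely generated linear groups are residually finite by Malcev's theorem.
This completes the proof of Theorem~\ref{main}.

The proof gives two further results.
The second was known for right-angled groups \cite{Se}
and for groups with two generators \cite{LX}.

\begin{cor}
Let $A$ be as in Theorem~\ref{main}.
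Then every subgroup $A_X$ is closed in the profinite topology of $A$.
Also, $A$ embeds in the group of units of its Hecke algebra,
that is, the quotient of $\Z[q,q^{-1}][A]$
by the relations $(s-1)(s+q^2)=0$ for $s\in S$.
\end{cor}

\begin{proof}
By Lemma~\ref{basic}(i) we have $\Psi(gh)=\Psi(g)+\rho(g)\Psi(h)$, so
\[
g\mapsto\begin{pmatrix}\rho(g)&\Psi(g)\\0&I\end{pmatrix}
\]
is a homomorphism to $GL_{2n}(\Lambda_0)$.
If $g\notin A_X$ then $\Psi(g)_{aa}\neq0$ for some $a\notin X$,
by (\ref{parabolic}).
Since $\Lambda_0$ is a finitely generated domain,
this entry remains non-zero in some finite quotient ring.
We obtain a finite quotient of $A$ in which $g$ lies outside the image of $A_X$.
For the second statement, $(\rho(s)-I)(\rho(s)+q^2I)=0$,
so the faithful representation $\rho$ factors through the Hecke algebra.
\end{proof}

We end with an example showing that the $x_{st}$ cannot all be set equal,
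even for a right-angled group.
It uses the commutator construction of \cite{B99}.
Arrange eight generators around a circle in the order
\[
a,\ c_1,\ c_2,\ c_3,\ b,\ d_3,\ d_2,\ d_1.
\]
Give neighbours the label $\infty$ and all other pairs the label $2$. Let
\[
g=c_1^2\,c_2^{-1}c_3^{-1}\,d_1^{-2}\,d_2\,d_3.
\]
Write $f_s$ for row $s$ of $C$,
and put $e'=\rho(g)e_b$ and $f'=f_b\,\rho(g)^{-1}$.
Then $\rho(a)=I-e_af_a$ and $\rho(gbg^{-1})=I-e'f'$, so
\begin{equation}
\label{comm}
\rho(a)\rho(gbg^{-1})-\rho(gbg^{-1})\rho(a)=(f_ae')\,e_af'-(f'e_a)\,e'f_a.
\end{equation}
Let $x_c$ be the product of the four indeterminates
along the path from $a$ to $b$ through the $c_i$, and define $x_d$ similarly.
Expand $\Psi(g)$ and $\Psi(g^{-1})$ by Lemma~\ref{basic}(i) and (\ref{power}).
Each of the two paths contributes one term, and we find
\[
f'e_a=-f_ae'=q^{-4}(1-q^2)(x_c-x_d).
\]
The $b$ coordinate of $e'$ is $1$,
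so row $b$ of (\ref{comm}) is $-(f'e_a)f_a$, which is not zero.
Thus $a$ and $gbg^{-1}$ do not commute in $A$.
However (\ref{comm}) vanishes when the $x_{st}$ are all equal.
The commutator of $a$ and $gbg^{-1}$ is therefore a non-trivial element,
of length at most $36$, in the kernel of the usual Burau representation.

\begin{thebibliography}{99}

\bibitem{BQ} A Bapat, H Queffelec,
{\em Some remarks about the faithfulness of the Burau representation of
Artin--Tits groups}, arXiv:2409.00144

\bibitem{BBB} V Bharathram, J\,S Birman, T\,E Brendle,
{\em The Burau representation of the braid group is faithful for $n=4$},
arXiv:2607.05283

\bibitem{B99} S Bigelow,
{\em The Burau representation is not faithful for $n=5$},
Geom. Topol. 3 (1999) 397--404

\bibitem{B01} S Bigelow,
{\em Braid groups are linear},
J. Amer. Math. Soc. 14 (2001) 471--486

\bibitem{BJP} R Blasco-Garc\'ia, A Juh\'asz, L Paris,
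{\em Note on the residual finiteness of Artin groups},
J. Group Theory 21 (2018) 531--537

\bibitem{BMP} R Blasco-Garc\'ia, C Mart\'inez-P\'erez, L Paris,
{\em Poly-freeness of even Artin groups of FC type},
Groups Geom. Dyn. 13 (2019) 309--325

\bibitem{CW} A\,M Cohen, D\,B Wales,
{\em Linearity of Artin groups of finite type},
Israel J. Math. 131 (2002) 101--123

\bibitem{Di} F Digne,
{\em On the linearity of Artin braid groups},
J. Algebra 268 (2003) 39--57

\bibitem{GP} E Godelle, L Paris,
{\em Basic questions on Artin--Tits groups},
in: Configuration Spaces, Edizioni della Normale, Pisa (2012) 299--311

\bibitem{Go} K Goldman,
{\em $2$--dimensional Shephard groups}, preprint (2024)

\bibitem{He} E Hecke,
{\em \"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung},
Math. Ann. 112 (1936) 664--699

\bibitem{HW} T Hsu, D\,T Wise,
{\em On linear and residual properties of graph products},
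Michigan Math. J. 46 (1999) 251--259

\bibitem{Hu} S\,P Humphries,
{\em On representations of Artin groups and the Tits conjecture},
J. Algebra 169 (1994) 847--862

\bibitem{Ja} K Jankiewicz,
{\em Residual finiteness of certain $2$--dimensional Artin groups},
Adv. Math. 405 (2022)

\bibitem{Kr} D Krammer,
{\em Braid groups are linear},
Ann. of Math. 155 (2002) 131--156

\bibitem{LX} G\,I Lehrer, N Xi,
{\em On the injectivity of the braid group in the Hecke algebra},
Bull. Austral. Math. Soc. 64 (2001) 487--493

\bibitem{LP} D\,D Long, M Paton,
{\em The Burau representation is not faithful for $n\geq6$},
Topology 32 (1993) 439--447

\bibitem{Mo} J\,A Moody,
{\em The Burau representation of the braid group $B_n$ is unfaithful for large $n$},
Bull. Amer. Math. Soc. 25 (1991) 379--384

\bibitem{PW} P Przytycki, D\,T Wise,
{\em Graph manifolds with boundary are virtually special},
J. Topol. 7 (2014) 419--435

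\bibitem{Se} P Sentinelli,
{\em Artin group injection in the Hecke algebra for right-angled groups},
Geom. Dedicata 214 (2021) 193--210

\bibitem{Sh} P\,B Shalen,
{\em Linear representations of certain amalgamated products},
J. Pure Appl. Algebra 15 (1979) 187--197

\bibitem{Sq} C\,C Squier,
{\em The Burau representation is unitary},
Proc. Amer. Math. Soc. 90 (1984) 199--202

\end{thebibliography}

\end{document}
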